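\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=25mm,right=25mm,top=30mm,bottom=30mm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ent}{\mathrm{ent}}

\title{Convergence to equilibrium for interlaced Hammersley processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the bead dynamics on lozenge tilings of the plane, a $(2+1)$-dimensional growth model made of interlaced Hammersley processes. For any asymmetry, we prove that the process started from an ergodic measure with non-extremal slope converges to the Gibbs measure with that slope. This identifies all its translation-invariant stationary measures.

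We also obtain the hydrodynamic limit when beads jump in both directions.
\end{abstract}

\section{Introduction}

Hammersley's process comes from the study of longest increasing subsequences \cite{Ham}. Aldous and Diaconis \cite{AD} showed that its translation-invariant stationary measures are the mixtures of Poisson processes, and used this to compute the Ulam constant. The analogous statement for the exclusion process is due to Liggett \cite{Lig}. For several one-dimensional systems of this kind, it is also known that every ergodic initial measure converges to the stationary measure of the same density \cite{MP,BM}.

A two-dimensional version of Hammersley's process was introduced by Borodin and Ferrari \cite{BF}, and has become the standard example of the anisotropic KPZ class. Its configurations are the lozenge tilings of the plane. For one integrable initial condition, they proved that the local statistics converge to those of the dimer Gibbs measures. Toninelli \cite{Ton} then allowed jumps in both directions and proved that these Gibbs measures are stationary. He left open the existence of other stationary measures (\cite{Ton}, Section 1). Uniqueness of the translation-invariant one for each slope is expected of growth models in general (\cite{ICM}, Section 2).

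We prove this uniqueness here, together with convergence to equilibrium. Let $e_1,e_2$ be the basis vectors of $\Z^2$ and $e_3=e_1+e_2$. A \emph{height function} is a map $h:\Z^2\to\Z$ such that
$$h(x+e_i)-h(x)\in\{0,1\}\qquad\text{for all }x\in\Z^2,\ i=1,2,3.$$
The compact set $\Omega$ of height functions modulo constants is in bijection with lozenge tilings. The lines $x+\Z e_3$ are called \emph{columns}, and the edge $\{x,x+e_3\}$ carries a \emph{bead} if $h(x+e_3)=h(x)$. Beads of adjacent columns are interlaced. Fix $p\in[0,1]$ and $q=1-p$. In the \emph{bead dynamics}, a bead may jump to each edge of its column which it can reach without breaking the interlacing:
\begin{itemize}
\item at rate $p$ in the direction $e_3$, which raises by one the heights of the sites it crosses;
\item at rate $q$ in the direction $-e_3$, which lowers them by one.
\end{itemize}
The process of \cite{BF} is the case $p=1$. (The letters $p$ and $q$ are exchanged in \cite{Ton}.)

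We say that $h$ has \emph{slope} $\rho=\rho(h)$ if $h(x)=\rho\cdot x+o(|x|)$. By the ergodic theorem and the Lipschitz property of $h$, the slope exists almost surely under any translation-invariant measure. It belongs to the triangle
$$\T=\{\rho\in\R^2;\ \rho_1\ge0,\ \rho_2\ge 0,\ \rho_1+\rho_2\le1\},$$
and $\rho_i$ is the conditional mean of $h(e_i)-h(0)$ given the invariant $\sigma$-field. A measure on $\Omega$ is \emph{Gibbs} if, given the heights outside any finite set, the heights inside are uniformly distributed. Sheffield \cite{She} (see also \cite{KOS}) proved that for each $\rho$ in the interior of $\T$ there is exactly one ergodic Gibbs measure $\pi_\rho$ with slope $\rho$. We write $\mu_t$ for the law on $\Omega$ at time $t$ of the process started from $\mu$.

\begin{theo}\label{Th:main}
Let $p\in[0,1]$, and let $\mu$ be a translation-invariant probability measure on $\Omega$ under which the slope is almost surely in the interior of $\T$. Then, weakly,
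$$\mu_t\xrightarrow[t\to\infty]{}\int\pi_{\rho(h)}\,\mu(dh).$$
In particular, such a measure $\mu$ is stationary if and only if it is a mixture of the measures $\pi_\rho$.
\end{theo}

No assumption is made on the distances between beads, and the convergence holds without averaging in time. The slopes left out are trivial. Under a translation-invariant measure, almost surely, no jump is possible if $\rho_1\rho_2=0$, and there is no bead if $\rho_1+\rho_2=1$. Translation invariance cannot be removed, see the end of Section \ref{Sec:conv}.

The one-dimensional proofs couple two copies of the process so that the number of sites where they differ cannot increase. This property fails here, since one misplaced bead can block beads in both adjacent columns. Only the sup-norm distance between height functions is contracted.

Our strategy is to combine this contraction with the growth of entropy. A balance identity around a single plaquette (Lemma \ref{Lem:balance}) shows that the uniform measure on a box is stationary up to boundary terms. It follows that the entropy per site cannot decrease and that all limit points are Gibbs. The remaining difficulty is to prevent the surface from splitting into regions of different slopes. For this we run a second process which stays at bounded distance from the first one and has almost maximal entropy. Such a splitting would cost it more entropy than it can lose.

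The entropy method goes back to Holley \cite{Hol}, and to \cite{Kun,JK} for irreversible systems with bounded rates. Checking stationarity in a box by a balance around one cell is done in \cite{BEGG} for one-dimensional discrete Hammersley processes. Summed over a torus, our identity gives the stationarity of the uniform measure found in \cite{Ton}.

Section \ref{Sec:LLN} only uses the construction of the process. We prove there a law of large numbers for the height function, valid for all $p$ and after the formation of shocks. To our knowledge it was only available in the totally asymmetric case \cite{LeT,LT}.

\section{Interlaced Hammersley processes}\label{Sec:process}

Jump rates are unbounded, and the process can explode from some initial conditions. We therefore begin by constructing it on a large enough set. Throughout, $|\cdot|$ is the sup norm and $\Lambda_r=\{x\in\Z^2;|x|\le r\}$.

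Each site $x$ has an \emph{up clock} of rate $p$ and a \emph{down clock} of rate $q$, all of them independent Poisson processes. When they ring, $h$ is replaced by $U_xh$ and $D_xh$ respectively, where for $j\ge0$
\begin{equation}\label{Eq:moves}
\begin{aligned}
U_xh(x-je_3)&=\max\Big\{h(x-je_3),\ \min_{i=1,2}h(x+e_i)-j\Big\},\\
D_xh(x+je_3)&=\min\Big\{h(x+je_3),\ \max_{i=1,2}h(x-e_i)+j\Big\},
\end{aligned}
\end{equation}
and the other heights are unchanged.

The beads cut each column into intervals of sites, called \emph{gaps}. The move $U_x$ does nothing unless $h(x+e_1)=h(x+e_2)=h(x)+1$, in which case we call it \emph{allowed}. It then raises by one the sites $y=x-je_3$, $j\ge 0$, of the gap of $x$, so that a bead jumps to $\{x,x+e_3\}$. These sites satisfy $h(y+e_i)=h(y)+1$ and $h(y-e_i)=h(y)$ for $i=1,2$, so the result is a height function. In the same way, $D_x$ is allowed when $h(x-e_1)=h(x-e_2)=h(x)-1$. The \emph{reflection} $h\mapsto-h(-\,\cdot)$ exchanges the two kinds of moves. Both are monotone in $h$ and commute with the addition of constants.

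Suppose that some set of clocks is declared \emph{active}. An \emph{evolution} is a family $(h_s)$ of height functions such that each $s\mapsto h_s(y)$ is a right-continuous step function, $h_s$ is obtained from $h_{s-}$ by \eqref{Eq:moves} when an active clock rings, and $h_s=h_{s-}$ at all other times. If finitely many clocks are active, the evolution is determined by $h_0$ and we call it \emph{truncated}.

Our first bound is the comparison with longest monotone subsequences used in \cite{Ton}.

\begin{lem}[Growth in one column]\label{Lem:column}
Let $\delta\in(0,1)$. There are variables $G_t(x)\ge0$, non-decreasing in $t$ and depending only on the clocks in $(0,t]$, such that $\E[\e^{G_t(x)}]\le \e^{C_0(1+t)}$ with $C_0=C_0(\delta)$ and, for every truncated evolution and $s\le t$,
\begin{equation}\label{Eq:column}
\begin{aligned}
h_s(x)&\le \sup_{m\ge0}\big[h_0(x+me_3)-(1-\delta)m\big]+G_t(x),\\
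h_s(x)&\ge \inf_{m\ge0}\big[h_0(x-me_3)+(1-\delta)m\big]-G_t(x).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
Let $\ell^+_m$ be the largest $k$ for which there are up rings at sites $x+j_1e_3,\dots,x+j_ke_3$, with $0\le j_1\le\dots\le j_k\le m$, at decreasing times in $(0,t]$. Define $\ell^-_m$ by reflection and set $G_t(x)=\sup_m[\max(\ell_m^+,\ell_m^-)-\delta m]$.

The quantity $u_s(j)=h_s(x+je_3)-j$ can only increase at an up ring at some $x+j'e_3$ with $j'\ge j$, and its new value is at most $u_{s-}(j')+1$. Going backwards in time we find $m$ such that $u_s(0)\le u_0(m)+\ell^+_m$. This gives the first inequality, and the second follows by reflection.

For $z\in(0,1)$ we have $\binom{m+k}{k}z^k(1-z)^m\le1$, hence
$$\E[\e^{\ell^\pm_m}]\le\sum_{k\ge0}\e^k\binom{m+k}{k}\frac{t^k}{k!}\le(1-z)^{-m}\exp(\e t/z).$$
Take $1-z=\e^{-\delta/2}$, multiply by $\e^{-\delta m}$ and sum over $m$.
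\end{proof}

For $\kappa\in(0,1)$, set
$$\T_\kappa=\{\rho\in\T;\ \rho_1+\rho_2\le1-\kappa\},\qquad \Psi(z)=\max_{\rho\in\T_\kappa}\rho\cdot z=(1-\kappa)\max(0,z_1,z_2).$$
A \emph{$\kappa$-profile} is a function $F:\R^2\to\R$ such that $F(x+z)-F(x)\le\Psi(z)$ for all $x,z$. A height function is \emph{admissible} if $h(x)=F(x)+o(|x|)$ for some $\kappa$ and some $\kappa$-profile $F$. This holds whenever $h$ has a slope with $\rho_1+\rho_2<1$.

In the next lemma we follow the labels of beads rather than their positions, as is done in \cite{LT} for the totally asymmetric process.

\begin{lem}[Propagation of discrepancies]\label{Lem:prop}
Let $\kappa\in(0,1)$, $t>0$ and $1\le A\le n$, with $n$ an integer, and put $\Lambda=\Lambda_{12n/\kappa}$. There is an event $\mathcal P(n,A,t)$, depending only on the clocks in $(0,t]$ and of probability at least
$$1-(2n+1)^2\Big(\frac{17At}{\kappa n}\Big)^n,$$
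on which the following holds. Let $F$ be a $\kappa$-profile with $F(0)=0$, and let $h,h'$ be two evolutions for which all the clocks of $\Lambda$ are active. If
$$h_0\le h'_0,\qquad h_s\le F+A,\qquad h'_s\ge F-A\qquad\text{on }\Lambda\text{ for all }s\le t,$$
then $h_s\le h'_s$ on $\Lambda_n$ for all $s\le t$.
\end{lem}

\begin{proof}
Let $M=\lfloor2A/\kappa\rfloor+1\le3A/\kappa$. Call $(y,k)\in\Lambda\times\Z$ a \emph{discrepancy} at time $s\le t$ if $h'_s(y)<k\le h_s(y)$, and call $\omega=y-ke_3$ its \emph{label}. A discrepancy satisfies $|k-F(y)|\le A$, hence $|k|\le A+|\omega|+(1-\kappa)|k|$. If $|\omega|\le4n$, this gives $|y|\le9n/\kappa$, so that all sites within distance $M$ of $y$ are in $\Lambda$.

Take such a discrepancy, and let $s>0$ be the time at which it first appears. There are two cases.
\begin{itemize}
\item An up ring at $x=y+je_3$ raises $h(y)$ to $k$. Then $j<M$, since otherwise
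$$k+M=h_s(y+Me_3)\le F(y)+(1-\kappa)M+A\le k+2A+(1-\kappa)M.$$
The ring therefore acts on $h'$ too, and \eqref{Eq:moves} gives $\min_ih'(x+e_i)<k+j=\min_ih(x+e_i)$. For some $i\in\{1,2\}$, the pair $(x+e_i,k+j)$ is thus a discrepancy before time $s$. Its label is $\omega+e_i$.
\item A down ring at $x=y-je_3$ lowers $h'(y)$ to $k-1$. In the same way $j<M$, and some pair $(x-e_i,k-j)$, with label $\omega-e_i$, is a discrepancy before time $s$.
\end{itemize}

A discrepancy with $y\in\Lambda_n$ has $|\omega|\le3n$, so this step can be repeated $n$ times. We obtain $n$ rings at decreasing times. Their clocks are determined by $y$ and by the choice, at each step, of the type of the ring, of $j<M$ and of $i$. The expected number of such sequences of rings is at most $(2n+1)^2(2Mt)^n/n!$, because $p+q=1$. Let $\mathcal P(n,A,t)$ be the event that there is none, and use $n!\ge(n/\e)^n$ and $6\e<17$.
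\end{proof}

\begin{lem}[Construction]\label{Lem:constr}
Almost surely, for every admissible $h_0$ there is a unique evolution with all clocks active such that $\sup_{s\le t}|h_s(x)-h_0(x)|=o(|x|)$ for each $t$. Given $t$ and a finite set $B$, there is $r$ such that it coincides on $B$, up to time $t$, with every truncated evolution from $h_0$ for which all the clocks of $\Lambda_r$ are active. The same holds from any initial time.
\end{lem}

\begin{proof}
It is enough to consider rational $\kappa$ and integer $t\ge1$. Take $\delta=\kappa/3$ and $A_n=\kappa n/(34t)$. By the Borel--Cantelli lemma, almost surely $G_t(x)=O(\log|x|)$ and $\mathcal P(n,A_n,t)$ holds for all large $n$.

Let $h_0=F+o(|x|)$, with $F(0)=0$. By \eqref{Eq:column}, $h_s(x)-F(x)=o(|x|)$ uniformly in $s\le t$ and in the truncation. For large $n$, Lemma \ref{Lem:prop} therefore applies, in both orders, to any two truncated evolutions which use all the clocks of $\Lambda_{12n/\kappa}$. They coincide on $\Lambda_n$ up to time $t$, and their common values define the required evolution. The same argument gives uniqueness. The events used also control every subinterval of $(0,t]$, which gives the last assertion.
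\end{proof}

From now on $(h_t)$ denotes this evolution. It is the process of \cite{Ton}, which is defined by a particular limit of truncations. It is monotone in $h_0$ and satisfies \eqref{Eq:column}, and its law is covariant under translations. It preserves admissibility and the slope, and by uniqueness it can be restarted at any time.

\section{Local balance and entropy}\label{Sec:entropy}

For a translation-invariant measure $\nu$, let $H_m(\nu)$ be the Shannon entropy of the increments $h(x+e_i)-h(x)$, for $x\in\{0,\dots,m-1\}^2$ and $i=1,2$. The entropy per site
$$\ent(\nu)=\lim_m m^{-2}H_m(\nu)=\inf_m m^{-2}H_m(\nu)$$
is upper semicontinuous. A \emph{pattern} is a height function $a$ on some box $\Lambda_r$, modulo constants, and $\nu(a)$ is the probability of seeing it there. Two patterns \emph{differ by a flip} if one is obtained from the other by raising a single site of $\Lambda_{r-1}$.

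\begin{theo}[Entropy production]\label{Th:entropy}
Let $\mu$ be translation-invariant, with $\rho_1+\rho_2<1$ almost surely.
\begin{itemize}
\item For all $t\ge0$, $\ent(\mu_t)\ge\ent(\mu)$.
\item If $a$ and $a'$ differ by a flip, then
\begin{equation}\label{Eq:flip}
\int_0^\infty\Big(\sqrt{\mu_t(a)}-\sqrt{\mu_t(a')}\Big)^2dt\le\log2.
\end{equation}
\end{itemize}
\end{theo}

\begin{proof}
We start with a single plaquette $\{x,x+e_1,x+e_2,x+e_3\}$, then treat a box, and finally let the box grow.

\begin{lem}[Local balance]\label{Lem:balance}
For every height function and every $x$,
$$\mathbf 1_{\{D_{x+e_3}\text{ allowed}\}}-\mathbf 1_{\{U_x\text{ allowed}\}}=h(x+e_3)-h(x+e_1)-h(x+e_2)+h(x).$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:balance}]
Assume $h(x)=0$. The triple $(h(x+e_1),h(x+e_2),h(x+e_3))$ is one of
$$(0,0,0),\quad(1,0,1),\quad(0,1,1),\quad(0,0,1),\quad(1,1,1).$$
Both sides are equal to $0,0,0,1,-1$ in these five cases.
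\end{proof}

\noindent{\bf The process in a box.}
For each plaquette contained in $\Lambda_n$, activate the up clock at its corner $x$ and the down clock at its corner $x+e_3$. By \eqref{Eq:moves}, the restriction to $\Lambda_n$ of this truncated evolution is a Markov chain on the patterns of $\Lambda_n$. Let $c(\eta,\eta')$ be its rates and $\nu^n_t$ its law. Write $H$ for the Shannon entropy and set
$$\mathcal D(\nu)=\sum_{\eta\ne\eta'}c(\eta,\eta')\Big(\sqrt{\nu(\eta)}-\sqrt{\nu(\eta')}\Big)^2.$$

\begin{lem}[Entropy in a box]\label{Lem:box}
For every $n\ge 1$ and every initial law,
\begin{equation}\label{Eq:box}
H(\nu^n_t)-H(\nu^n_0)\ge\int_0^t\mathcal D(\nu^n_s)\,ds-7nt.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:box}]
Let $N^+(\eta)$ and $N^-(\eta)$ count the active up and down moves allowed in $\eta$. When Lemma \ref{Lem:balance} is summed over the plaquettes of $\Lambda_n$, only the corners remain:
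$$|N^-(\eta)-N^+(\eta)|=|\eta(n,n)-\eta(n,-n)-\eta(-n,n)+\eta(-n,-n)|\le2n.$$

Fix $\eta'$ and consider an active allowed move $U_x\eta=\eta'$. Let $y=x-je_3$ be the raised site of $\Lambda_n$ with the largest $j$. In $\eta'$, the first bead after $y$ in the direction $e_3$ lies on $\{x,x+e_3\}$. Thus $y$ determines $x$ and $\eta$.

If $y-e_3\in\Lambda_n$, then $\eta(y-e_3)=\eta(y)$, hence $\eta'(y-e_1)=\eta'(y-e_2)=\eta'(y)-1$. In this case $D_y$ is active and allowed in $\eta'$. Otherwise $y$ is the first site of one of the $4n+1$ columns of $\Lambda_n$. The number of up moves leading to $\eta'$ is therefore at most
$$N^-(\eta')+4n+1\le N^+(\eta')+7n.$$
By reflection, at most $N^-(\eta')+7n$ down moves lead to $\eta'$. Hence
\begin{equation}\label{Eq:inout}
\sum_{\eta\ne\eta'}c(\eta,\eta')\le\sum_{\eta\ne\eta'}c(\eta',\eta)+7n.
\end{equation}

By continuity we may assume that $\nu^n_0$, and so $\nu=\nu^n_t$, has full support. Using $\alpha\log(\alpha/\beta)\ge(\sqrt\alpha-\sqrt\beta)^2+\alpha-\beta$ and then \eqref{Eq:inout}, we get
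\begin{align*}
\frac{d}{dt}H(\nu^n_t)&=\sum_{\eta\ne\eta'}c(\eta,\eta')\,\nu(\eta)\log\frac{\nu(\eta)}{\nu(\eta')}\\
&\ge\mathcal D(\nu)+\sum_{\eta\ne\eta'}c(\eta,\eta')\big(\nu(\eta)-\nu(\eta')\big)\ge\mathcal D(\nu)-7n.\qedhere
\end{align*}
\end{proof}

\noindent{\bf Infinite volume.}
Let $\nu^n_0$ be the restriction of $\mu$, and fix $t$ and a box $B$. By Lemma \ref{Lem:constr} and translation invariance, the total variation distance between the restrictions of $\nu_s^n$ and $\mu_s$ to $z+B$ tends to $0$ as $n\to\infty$, uniformly in $s\le t$ and $z\in\Lambda_{n-\sqrt n}$.

Fix $m$, and cover all but $o(n^2)$ sites of $\Lambda_n$ by disjoint squares of side $m$ contained in $\Lambda_{n-\sqrt n}$. Subadditivity of entropy gives
$$\limsup_{n}\frac{H(\nu^n_t)}{4n^2}\le\frac{H_m(\mu_t)}{m^2}.$$
On the other hand $H(\nu^n_0)\ge4n^2\ent(\mu)$. The first assertion follows from \eqref{Eq:box} by letting $n$, and then $m$, tend to infinity.

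Now let $a'$ be obtained from $a$ by raising $x$. Since both are height functions, $a(x+e_i)=a(x)+1$ and $a(x-e_i)=a(x)$ for $i=1,2,3$. Hence $U_{z+x}$ is a bijection from the configurations showing $a$ on $z+\Lambda_r$ to those showing $a'$, with inverse $D_{z+x}$. By the triangle inequality in $\ell^2$, these two clocks contribute to $\mathcal D(\nu^n_s)$ at least
$$\Big(\sqrt{\nu^n_s(a\text{ on }z+\Lambda_r)}-\sqrt{\nu^n_s(a'\text{ on }z+\Lambda_r)}\Big)^2.$$
Sum over $z\in\Lambda_{n-\sqrt n}$ and use $H(\nu_t^n)\le(2n+1)^2\log2$ in \eqref{Eq:box}. Dividing by $4n^2$ and letting $n$, then $t$, tend to infinity gives \eqref{Eq:flip}.
\end{proof}

\section{Convergence to the Gibbs measures}\label{Sec:conv}

We need one classical fact on counting tilings: the variational principle of Cohn, Kenyon and Propp \cite{CKP} for planar boundary values (see \cite{Gor}, Lectures 5--8, for lozenges). Let $Z_m(h)$ be the number of height functions on $\{0,\dots,m\}^2$ which agree with $h$ on the boundary of this square. There is a continuous concave function $\sigma$ on $\T$, strictly concave in the interior, such that
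\begin{equation}\label{Eq:CKP}
m^{-2}\log Z_m(h)\xrightarrow[m\to\infty]{}\sigma(\rho)\qquad\text{whenever $h$ has slope $\rho$.}
\end{equation}
For a translation-invariant $\nu$, conditioning on the boundary gives $H_m(\nu)\le4m\log2+\int\log Z_m\,d\nu$. Since $Z_m\le2^{m^2}$, dominated convergence yields
\begin{equation}\label{Eq:maxent}
\ent(\nu)\le\int\sigma(\rho(h))\,\nu(dh).
\end{equation}

\begin{proof}[Proof of Theorem \ref{Th:main}]
By conditioning on the slope and dominated convergence, we may assume that the slope is $\mu$-almost surely equal to some $\rho$ in the interior of $\T$. Let $t_n\to\infty$ be such that $\mu_{t_n}$ converges to a measure $\nu$. As $\Omega$ is compact, it suffices to identify $\nu$. We show successively that
\begin{enumerate}
\item the slope is $\nu$-almost surely equal to $\rho$;
\item $\nu$ is a Gibbs measure;
\item $\nu=\pi_\rho$.
\end{enumerate}

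\begin{lem}[The slope does not split]\label{Lem:slope}
We have $\rho(h)=\rho$ for $\nu$-almost every $h$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:slope}]
Let $\theta$ be the law of the slope under $\nu$. The dynamics preserves the slope, so $h(e_i)-h(0)$ has mean $\rho_i$ under each $\mu_t$, for $i=1,2$. The same is then true under $\nu$, which means that $\theta$ has mean $\rho$.

Draw $h_0$ from $\mu$ and fix $m$. Cut the plane into squares of side $m$ by a grid with an independent uniform shift. Keep the heights on the grid, and resample those inside the squares, uniformly and independently. This gives a height function $\tilde h_0$ with $|\tilde h_0-h_0|\le m$, whose law $\tilde\mu$ is translation-invariant. Conditioning on $h_0$ and on the grid can only decrease entropy, hence
$$\ent(\tilde\mu)\ge m^{-2}\int\log Z_m\,d\mu.$$

Run both processes with the same clocks. By monotonicity, $|\tilde h_t-h_t|\le m$ for all $t$. Along a subsequence of $(t_n)$, their joint law on $\Omega^2$ converges to a coupling of $\nu$ and of a translation-invariant measure $\tilde\nu$. Under this coupling the difference of the two height functions has oscillation at most $2m$, since this condition is closed. The slope therefore has law $\theta$ under $\tilde\nu$ as well. By \eqref{Eq:maxent}, upper semicontinuity and Theorem \ref{Th:entropy},
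$$\int\sigma\,d\theta\ \ge\ \ent(\tilde\nu)\ \ge\ \ent(\tilde\mu)\ \ge\ m^{-2}\int\log Z_m\,d\mu.$$

The left-hand side does not depend on $m$, so \eqref{Eq:CKP} gives $\int\sigma\,d\theta\ge\sigma(\rho)$. As $\rho$ is an interior point, a supporting affine function of $\sigma$ at $\rho$ lies strictly above $\sigma$ at all other points. Since $\theta$ has mean $\rho$, it is the Dirac mass at $\rho$.
\end{proof}

\begin{lem}[Limit points are Gibbs]\label{Lem:Gibbs}
The measure $\nu$ is a Gibbs measure.
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:Gibbs}]
Let $a$ and $a'$ differ by a flip. By \eqref{Eq:flip}, there are $s_n\ge t_n$ such that $s_n-t_n\to0$ and $\mu_{s_n}(a)-\mu_{s_n}(a')\to0$. We claim that $\mu_{s_n}$ also converges to $\nu$.

A bead can only land on a given edge when one of two clocks rings, and their total rate is $1$. The expected number of jumps to this edge during $(t_n,s_n]$ is thus at most $s_n-t_n$. By translation invariance, the expected number of jumps from this edge is the same. Moreover, the height at a site $x$ does not change until one of the two beads delimiting its gap jumps. For every $M$, we get
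$$\P\big(h_{s_n}(x)\ne h_{t_n}(x)\big)\le\mu_{t_n}(\text{the gap of $x$ has more than $M$ sites})+2M(s_n-t_n).$$
The event on the right is local, and by Lemma \ref{Lem:slope} all gaps are $\nu$-almost surely finite. Letting $n$ and then $M$ tend to infinity proves the claim.

Hence $\nu(a)=\nu(a')$. It is classical that two height functions on a box with the same boundary values are connected by flips. They therefore have the same probability under $\nu$. As this holds for every box, $\nu$ is Gibbs.
\end{proof}

The ergodic components of a translation-invariant Gibbs measure are Gibbs (\cite{Geo}, Chapter 14). Those of $\nu$ have slope $\rho$, so Sheffield's theorem gives $\nu=\pi_\rho$. This proves the convergence, and shows that a stationary $\mu$ is a mixture of the measures $\pi_\rho$. The converse is Theorem 2.4 of \cite{Ton}.
\end{proof}

\subsection*{Without translation invariance}
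The existence of analogues of blocking measures is also raised in \cite{Ton}. Here is a simple example. If $h$ only takes the values $0$ and $1$, each move changes a single site, and the boundary of $\{h=1\}$ evolves as an asymmetric simple exclusion process. Take $0<q<p$, and let $h$ be the indicator of $\Z_+^2\setminus Y$, where the Young diagram $Y$ has probability proportional to $(q/p)^{|Y|}$. This law is reversible for the bead dynamics and is not Gibbs. We do not attempt to classify such measures.

\section{Law of large numbers for the height function}\label{Sec:LLN}

Fix $\kappa\in(0,1)$. For $\rho\in\T_\kappa$, set
$$V(\rho)=\frac{p-q}{\pi}\,\frac{\sin(\pi\rho_1)\sin(\pi\rho_2)}{\sin(\pi(\rho_1+\rho_2))},\qquad V(0)=0.$$
This function is Lipschitz, and we extend it to a Lipschitz function on $\R^2$. Given a $\kappa$-profile $f$, let $w$ be the Lipschitz viscosity solution \cite{CIL} of
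$$\partial_tw=V(\nabla w),\qquad w(0,\cdot)=f.$$
By comparison with its translates, $w(t,\cdot)$ is a $\kappa$-profile for all $t$, and $w$ does not depend on the extension.

\begin{theo}\label{Th:LLN}
Let $p\in[0,1]$. Let $(h^L_0)_{L\ge1}$ be height functions such that $L^{-1}h_0^L(\lfloor Lx\rfloor)\to f(x)$ for all $x$ and, for some $\eps_L\to0$,
\begin{equation}\label{Eq:initial}
h^L_0(x+z)-h_0^L(x)\le\Psi(z)+\eps_LL\qquad\text{for all }x,z\in\Z^2.
\end{equation}
Then almost surely $L^{-1}h^L_{Lt}(\lfloor Lx\rfloor)\to w(t,x)$, locally uniformly in $(t,x)\in\R_+\times\R^2$.
\end{theo}

Each $h^L_0$ is admissible, being within $\eps_LL$ of the $\kappa$-profile $\inf_y[h_0^L(y)+\Psi(\cdot-y)]$.

For the totally asymmetric process, this limit was obtained by Legras and Toninelli \cite{LeT} before shocks or for convex data, and by Lerouvillois and Toninelli \cite{LT} for all times. The proof in \cite{LT} relies on a linear bound for the propagation of information. With jumps in both directions, Lemma \ref{Lem:prop} only gives a polynomial bound. We therefore use it on time intervals of fixed length, and compare on each of them with a new, independent stationary process.

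We need two facts on the process $(g_t)$ started from $\pi_\rho$ with $g_0(0)=0$:
\begin{equation}\label{Eq:stat}
g_0(x)=\rho\cdot x+O(\log|x|)\ \text{ a.s.},\qquad g_t(0)/t\to V(\rho)\ \text{ in probability.}
\end{equation}
The second is Theorem 3.1 of \cite{Ton}, with the speed computed in \cite{CF}. For the first, recall that the increments of $g_0$ along a lattice line form a discrete sine process \cite{KOS,Gor}. Thus $g_0(x+me_i)-g_0(x)$ is distributed as a sum of independent Bernoulli variables with total variance $O(\log m)$, and we apply Bernstein's inequality and the Borel--Cantelli lemma. When $\rho_1\rho_2=0$ we take instead $g_0(x)=\lfloor\rho\cdot x\rfloor$, which never moves and also satisfies \eqref{Eq:stat}. In both cases $g_t-g_t(0)$ has the law of $g_0$.

\begin{proof}[Proof of Theorem \ref{Th:LLN}]
We use Lemma \ref{Lem:column} with $\delta=\kappa/3$. In the next two lemmas, $\rho\in\T_\kappa$ and $\eps>0$ are fixed. For a large integer $T$, put $R=T^3$ and $\Lambda=\Lambda_{12R/\kappa}$.

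\begin{lem}[One block]\label{Lem:one}
There are variables $X_T\ge0$, functions of $g_0$ and of the clocks in $(0,T]$, such that $\E[\e^{\lambda X_T/T}]\to1$ as $T\to\infty$ for every $\lambda>0$ and, for all admissible $h_0$ and $x\in\Lambda_R$,
\begin{equation}\label{Eq:one}
h_T(x)\le(V(\rho)+\eps)T+X_T+\sup_{y\in\Lambda,\,m\ge0}\big[h_0(y+me_3)-\rho\cdot(y-x)-(1-\delta)m\big].
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:one}]
Let $G^*=\max_\Lambda G_T$. Then $\E[\e^{G^*}]\le\e^{C_1T}$ for some $C_1=C_1(\kappa)\ge 1$. Put $A=(2C_1+\eps)T$, run $g$ with the same clocks as $h$, and let $\mathcal G$ be the event that
\begin{itemize}
\item $G^*\le2C_1T$ and $\mathcal P(R,A,T)$ holds;
\item $g_0(y-me_3)\ge\rho\cdot y-(1-\delta)m-\eps T/3$ for all $y\in\Lambda$ and $m\ge0$;
\item $g_T(x)\le\rho\cdot x+(V(\rho)+\eps/3)T$ for all $x\in\Lambda_R$.
\end{itemize}
By \eqref{Eq:stat}, and because $AT/R\to0$, we have $\P(\mathcal G)\to1$. Set $X_T=(G^*+|V(\rho)|T)\mathbf 1_{\mathcal G^c}$. For $T\ge2\lambda$, Jensen's inequality gives $\E[\e^{2\lambda G^*/T}]\le\e^{2\lambda C_1}$. The Cauchy--Schwarz inequality then shows that $\E[\e^{\lambda X_T/T}]\to1$.

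On $\mathcal G^c$, \eqref{Eq:one} follows from \eqref{Eq:column} by taking $y=x$. On $\mathcal G$, write the supremum in \eqref{Eq:one} as $b+\rho\cdot x$. We may assume that $b$ is finite, and we put $b'=\lceil b+\eps T/3\rceil$. By the definition of $\mathcal G$ and \eqref{Eq:column}, for $y\in\Lambda$ and $s\le T$,
$$h_0(y)-b'\le g_0(y),\qquad h_s(y)-b'\le\rho\cdot y+A,\qquad g_s(y)\ge\rho\cdot y-A.$$
Lemma \ref{Lem:prop} yields $h_T\le b'+g_T$ on $\Lambda_R$, which implies \eqref{Eq:one} when $T\ge3/\eps$.
\end{proof}

For $r\ge0$, set
$$Q_{\rho,r}(z)=\max\{\rho\cdot z,\ \Psi(z)+\delta|z|-r\}.$$

\begin{lem}[Many blocks]\label{Lem:many}
There are $T,K,C$ such that, for each $N\ge1$, the following holds with probability at least $1-C\e^{-N}$. For all admissible $h_0$ and all $s\in[NT,(N+1)T]$,
\begin{equation}\label{Eq:many}
h_s(0)\le(V(\rho)+2\eps)NT+\sup_{z\in\Z^2}\big[h_0(z)-Q_{\rho,KNT}(z)\big].
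\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{Lem:many}]
For $1\le i\le N$ and $c\in R\Z^2$, let $X_{i,c}$ be the variable of Lemma \ref{Lem:one} for the time interval $((i-1)T,iT]$ and the box centred at $c$. Each is built with its own independent copy of $g_0$. Let $G$ be the variable $G_T(0)$ for the interval $(NT,(N+1)T]$. Variables attached to different time intervals are independent.

We go backwards in time, applying \eqref{Eq:column} once and then \eqref{Eq:one} $N$ times. This produces \emph{paths} $x_N,\dots,x_0$ with $x_N=m_{N+1}e_3$ and
$$c_i=R\lfloor x_i/R\rfloor,\qquad y_i\in c_i+\Lambda,\qquad x_{i-1}=y_i+m_ie_3\qquad(1\le i\le N),$$
all the $m_i$ being non-negative. Write $m=\sum_im_i$ and $\zeta=\sum_i(y_i-x_i)$, so that $x_0=\zeta+me_3$ and $|\zeta|\le13RN/\kappa$. We obtain
$$h_s(0)\le(V(\rho)+\eps)NT+\mathcal E+\sup_{\text{paths}}\big[h_0(x_0)-\rho\cdot\zeta-(1-2\delta)m\big],$$
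where the error
$$\mathcal E=G+\sup_{\text{paths}}\Big[\sum_{i=1}^NX_{i,c_i}-\delta m\Big]$$
does not depend on $h_0$. We have $\rho\cdot e_3\le1-2\delta$ and $\Psi(x_0)+\delta|x_0|\le(1-2\delta)m+|\zeta|$. Therefore
$$\rho\cdot\zeta+(1-2\delta)m\ge Q_{\rho,KNT}(x_0),\qquad\text{with }K=26R/(\kappa T).$$

It remains to bound $\mathcal E$. Let $j_i=\lfloor m_i/R\rfloor$. The centre $c_N$ is determined by $j_{N+1}$. Given $c_i$ and $j_i$, there are at most $C_2=C_2(\kappa)$ possible values of $c_{i-1}$. Choose $\lambda\ge1$ such that
$$2C_2(1-\e^{-\delta})^{-1}\le\e^{\lambda\eps-1},$$
and then $T\ge\lambda$ so large that $\E[\e^{\lambda X_T/T}]\le2$. Note that $\lambda m_i/T\ge j_i$. Summing over $j_2,\dots,j_{N+1}$ and over the centres, and using independence, we get
$$\E[\e^{\lambda\mathcal E/T}]\le\E[\e^{G}]\,\big(2C_2(1-\e^{-\delta})^{-1}\big)^N\le C\e^{(\lambda\eps-1)N}.$$
Hence $\P(\mathcal E>\eps NT)\le C\e^{-N}$.
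\end{proof}

\noindent{\bf Upper bound.}
Following \cite{BS}, we consider the upper semicontinuous function
$$u(t,x)=\limsup_{L\to\infty,\ (t',x')\to(t,x)}L^{-1}h^L_{Lt'}(\lfloor Lx'\rfloor).$$
By \eqref{Eq:column}, \eqref{Eq:initial} and the Borel--Cantelli lemma, almost surely, for large $L$, all $t\le L^2$ and all $x\in\Z^2$,
\begin{equation}\label{Eq:apriori}
|h^L_t(x)-h_0^L(x)|\le\eps_LL+G_t(x)\le\eps_LL+C_0(2+t)+\sqrt L+3\log(1+|x|).
\end{equation}
In particular $|u(t,x)-f(x)|\le C_0t$. Also, almost surely for large $L$, the translates of \eqref{Eq:many} to all sites of $\Lambda_{L^2}$ and all integer starting times up to $L^2$ hold for every $N\ge\sqrt L$.

Fix $t\ge0$, $s>0$ and $x\in\R^2$. We apply these translates with starting time $\lfloor Lt\rfloor$, along a sequence which realizes $u(t+s,x)$. By \eqref{Eq:initial} and \eqref{Eq:apriori}, for $B\ge 1$ and large $L$, the part $|z|>BL$ of the supremum is at most $(C'-\delta B/2)L$, where $C'$ does not depend on $B$. We can thus restrict $z/L$ to a compact set and pass to the limit:
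\begin{equation}\label{Eq:macro}
u(t+s,x)\le(V(\rho)+2\eps)s+\sup_{z\in\R^2}\big[u(t,x+z)-Q_{\rho,Ks}(z)\big].
\end{equation}

We next make $K$ independent of $\rho$. For $\rho'\in\T_\kappa$, the linear term in $Q_{\rho',Ks}(z)$ can only be the larger one when $\delta|z|\le Ks$. Hence
$$Q_{\rho',Ks}\le Q_{\rho,Ks}+2|\rho-\rho'|Ks/\delta,$$
and \eqref{Eq:macro} holds, with $3\eps$ in place of $2\eps$, for all $\rho'\in\T_\kappa$ close to $\rho$. It also remains true when $K$ is increased. Cover $\T_\kappa$ by finitely many such neighbourhoods, and let $\eps$ run through a sequence tending to $0$. We find that almost surely, for every $\eps>0$, there is $K$ such that \eqref{Eq:macro} holds for all $\rho\in\T_\kappa$ and all $t,s,x$. By Lemma \ref{Lem:visc} in the appendix, $u\le w$.

\medskip
\noindent{\bf Lower bound.}
The reflection exchanges $p$ and $q$, preserves \eqref{Eq:initial} and replaces $w(t,x)$ by $-w(t,-x)$. The upper bound for the reflected process is therefore the matching lower bound. Since both bounds hold along every sequence $(t',x')\to(t,x)$, the convergence is locally uniform.
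\end{proof}

\appendix
\section{Comparison with the viscosity solution}

The following deterministic statement is proved by the usual doubling of variables \cite{CIL}. We keep the notation of Section \ref{Sec:LLN} and write $\|\cdot\|$ for the Euclidean norm.

\begin{lem}\label{Lem:visc}
Let $u$ be upper semicontinuous, with $|u(t,x)-f(x)|\le C_0t$. Assume that for every $\eps>0$ there is $K$ such that \eqref{Eq:macro} holds for all $\rho\in\T_\kappa$, $t\ge0$, $s>0$ and $x\in\R^2$. Then $u\le w$.
\end{lem}

\begin{proof}
Suppose that $u(t_1,x_1)>w(t_1,x_1)$. Take $\tau>t_1$ and $\gamma>0$ such that $(u-w)(t_1,x_1)>\gamma/(\tau-t_1)$. Let $\eps=\gamma/(4\tau^2)$ and let $K$ be the corresponding constant. Choose $\beta\in(0,\delta/2]$ so small that $2\beta K/\delta\le\eps$ and
$$c:=(u-w)(t_1,x_1)-\frac{\gamma}{\tau-t_1}-\beta|x_1|>0.$$
For $\alpha>0$ consider, with $0\le t<\tau$ and $r\ge0$,
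$$\Phi(t,x,r,y)=u(t,x)-w(r,y)-\frac{\|x-y\|^2+(t-r)^2}{2\alpha}-\frac{\gamma}{\tau-t}-\beta|x|.$$
As $w$ is Lipschitz, $u(t,x)-w(r,y)\le C(t+|t-r|+\|x-y\|)$. Thus $\Phi$ reaches its maximum, which is at least $c$, at some $(t_0,x_0,r_0,y_0)$. Moreover $|t_0-r_0|+\|x_0-y_0\|=O(\sqrt\alpha)$ and $c\le Ct_0+O(\sqrt\alpha)$. We fix $\alpha$ small enough to have $t_0,r_0>0$, and put
$$a=(t_0-r_0)/\alpha,\qquad \rho=(x_0-y_0)/\alpha.$$

A smooth function with derivatives $(a,\rho)$ touches $w$ from below at $(r_0,y_0)$. Since $w$ is a supersolution, $a\ge V(\rho)$. Since $w(r_0,\cdot)$ is a $\kappa$-profile, $\rho\cdot z\le\Psi(z)$ for all $z$, that is, $\rho\in\T_\kappa$.

Let $0<s\le t_0$. Comparing the maximum of $\Phi$ with its values at $(t_0-s,x_0+z,r_0,y_0)$ and at $(t_0-s,x_0+z,r_0,y_0+z)$ gives
$$u(t_0-s,x_0+z)\le u(t_0,x_0)-(a+4\eps)s+\frac{s^2}{2\alpha}+\beta|z|+\min\Big\{\rho\cdot z+\frac{\|z\|^2}{2\alpha},\ \Psi(z)\Big\}.$$
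After subtraction of $Q_{\rho,Ks}(z)$, the terms depending on $z$ are at most
$$\beta|z|+\min\big\{\|z\|^2/(2\alpha),\ Ks-\delta|z|\big\}.$$
This is non-positive if $|z|\ge2Ks/\delta$, and at most $\eps s+O(s^2)$ otherwise. Inequality \eqref{Eq:macro} with $t=t_0-s$ and $x=x_0$ now yields
$$0\le(V(\rho)-a-\eps)s+O(s^2).$$
For small $s$ this contradicts $a\ge V(\rho)$.
\end{proof}

\end{document}
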